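\documentclass{amsart}

\usepackage{amsmath,amsfonts,amssymb,amsthm}
\usepackage[hidelinks]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{question}[theorem]{Question}

\DeclareMathOperator{\supp}{supp}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\eps}{\varepsilon}
\newcommand{\normal}[1]{\langle\!\langle #1 \rangle\!\rangle}

\begin{document}

\title[One-relator solvable groups]{One-relator solvable groups with undecidable word problem}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that, for every $n\geqslant 3$, there is a two-generator group with a single defining relation in the variety of solvable groups of derived length at most $n$ whose word problem is undecidable. This answers a question of Kargapolov. The isomorphism problem for these groups is undecidable too, whereas the quotient of a one-relator group by any finite term of its rational derived series has decidable word problem.
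\end{abstract}

\maketitle

\section{Introduction}

Let $F$ be a free group of finite rank, let $w\in F$ and let $G = F/\normal{w}$. Write $G^{(n)}$ for the $n^{\text{th}}$ term of the derived series, with $G^{(0)} = G$. Then
\[
S_n(w) := F/\normal{w}F^{(n)}\cong G/G^{(n)}
\]
is the group given by the \emph{single defining relation $w$ in the variety of solvable groups of derived length at most $n$}.

Magnus solved the word problem for $G$ in \cite{Ma32}; see \cite{LN25} for a survey of one-relator groups. In 1969 Kargapolov asked whether the word problem for $S_n(w)$ is always decidable when $n\geqslant 3$ \cite[Problem 3.16]{Kou}, and the question reappears in \cite{BMS02}. For $n\leqslant 2$ it is decidable, because finitely generated metabelian groups are residually finite \cite{Ha59}. If several relations are allowed, then undecidable examples were found by Remeslennikov for $n\geqslant 5$ \cite{Re73} and by Kharlampovich for $n = 3$ \cite{Kh81}. For a single relation, the closest result we know of is positive. Gupta and Romanovskii solved the word problem when $w$ is not a proper power modulo the first term of the derived series that does not contain it \cite{GR06}. We show that in general the answer is negative.

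\begin{theorem}
\label{main}
Let $F$ be a free group of rank two. For every $n\geqslant 3$ there is a word $w\in F^{(n-2)}$ such that $S_n(w)$ has undecidable word problem.
\end{theorem}

Neither the rank nor the bound on $n$ can be lowered. The same construction also settles the isomorphism problem, which was shown to be undecidable for finitely presented groups of derived length three by Baumslag, Gildenhuys and Strebel \cite{BGS85}.

\begin{theorem}
\label{isomorphism}
Let $F$ be a free group of rank two and let $n\geqslant 3$. No algorithm decides, on input $w, w'\in F$, whether $S_n(w)\cong S_n(w')$.
\end{theorem}

Our starting point is Linton's study of the \emph{rational derived series} \cite{Li24}, given by $G_{\Q}^{(0)} = G$ and $G_{\Q}^{(i+1)} = \ker(G_{\Q}^{(i)}\to H_1(G_{\Q}^{(i)}, \Q))$. He passes from one term to the next by computing the homology of a cover of the presentation complex. Since there is one orbit of 2-cells, this is the module of cycles modulo the multiples $\alpha\delta$ of a single cycle $\delta$. The deck group is locally indicable, and he uses extreme terms of supports to show that $\alpha\delta$ is supported in the support of $\delta$ only if $\alpha$ is a scalar. We ask more generally how far the support of $\alpha\delta$ controls that of $\alpha$. Along the rational derived series the control is effective.

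\begin{theorem}
\label{rational}
There is an algorithm that, on input words $w, x\in F$ and an integer $n\geqslant 0$, decides whether $x\in G^{(n)}_{\Q}$, where $G = F/\normal{w}$.
\end{theorem}

\begin{corollary}
\label{torsion_free}
If $G^{(i)}/G^{(i+1)}$ is torsion-free for all $i\leqslant n-2$, then $S_n(w)$ has decidable word problem.
\end{corollary}

Corollary \ref{torsion_free} overlaps with the result of Gupta and Romanovskii. Its role here is to locate our examples. For the word in Theorem \ref{main}, the factors with $i\leqslant n-3$ are those of $F$ and so are torsion-free. Thus a single factor with torsion is enough to make the problem undecidable.

When $n = 3$, our relator is $w = [a, b]^2v$ with $v\in F''$. The group $G'/G''$ is then a direct sum of copies of $\Z/2\Z$ indexed by $\Z^2$. After inverting $2$, the module $G''/G'''$ can be studied one character of this group at a time. A character is a binary picture on $\Z^2$, and we choose $v$ so that each translate of $\delta$ reads the picture nearby and imposes a relation depending on what it sees. In this way one relator does the work of many, and these relations check whether the picture is a tiling. We make the elements being tested have order dividing $3$, so that nothing is lost by inverting $2$.

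Characters of lamplighter groups were used to encode computations by Grabowski, in his work on zero divisors and $\ell^2$-cohomology \cite{Gr15}. Tilings were used for membership problems in metabelian groups by Lohrey and Steinberg \cite{LS11}. Our passage from $n$ to $n+1$ is a variant of the embedding method of Neumann and Neumann \cite{NN59}. Apart from standard facts, the proofs rely only on Higman's theorem that group rings of locally indicable groups over $\Q$ are domains \cite{Hi40} and, for Theorem \ref{isomorphism}, on a theorem of Gurevich and Koryakov \cite{GK72} stated below.

\section{Dividing by the relator in locally indicable quotients}

Let $N$ be a normal subgroup of $G = F/\normal{w}$, let $\Gamma = G/N$ and let $Y$ be the corresponding cover of the presentation complex. For $R = \Z$ or $\Q$, the module $C_1(Y, R)$ is a free left $R\Gamma$-module with one coordinate for each generator of $F$. A word $x\in F$ labels a path from the base vertex and so determines a 1-chain $[x]$, which is a cycle when $x$ represents an element of $N$. Putting $\delta = [w]$, we have
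\begin{equation}
\label{homology}
H_1(N, R) = Z_1(Y, R)/R\Gamma\cdot\delta.
\end{equation}
The next lemma is an effective version of the support lemma in \cite[Section 4]{Li24}.

\begin{lemma}
\label{support}
Let $\Gamma$ be a finitely generated group with a normal series $\Gamma = H_0\geqslant \ldots\geqslant H_n = 1$ whose factors are torsion-free abelian. Suppose we are given algorithms that
\begin{enumerate}
\item decide whether a word represents an element of $H_i$;
\item compute the space of $\Q$-linear relations among the images in $(H_i/H_{i+1})\otimes\Q$ of finitely many given elements of $H_i$.
\end{enumerate}
Then, given $0\neq d\in \Q\Gamma$ and a finite set $T\subset \Gamma$, we can compute a finite set $U\subset \Gamma$ such that $\supp(\alpha d)\subset T$ implies $\supp(\alpha)\subset U$ for all $\alpha\in\Q\Gamma$.
\end{lemma}

\begin{proof}
The group $\Gamma$ is locally indicable, so $\Q\Gamma$ is a domain. We prove the statement with $H_i$ in place of $\Gamma$, by downward induction on $i$. For $i = n$ take $U = \{1\}$. Now let $i<n$. We may assume that $T\neq\emptyset$.

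Let $E$ be the subgroup generated by $T\cup\supp(d)$, and let $\alpha\neq 0$ satisfy $\supp(\alpha d)\subset T$. The part of $\alpha$ supported in a coset $gE\neq E$ is annihilated by $d$, so $\alpha\in \Q E$. Using (2), compute an epimorphism $f\colon E\to \Z^r$ with kernel $E\cap H_{i+1}$, and grade $\Q E$ by $f$. Since $\Q E$ is a domain, the maximum of each coordinate of $f$ on $\supp(\alpha d)$ is the sum of its maxima on $\supp(\alpha)$ and on $\supp(d)$. The same holds for minima. Hence we can compute a finite set $B\subset \Z^r$, independent of $\alpha$, which contains $f(\supp(\alpha))$.

Order $\Z^r$ lexicographically, let $d^+$ be the homogeneous component of $d$ of largest degree and choose $g\in \supp(d^+)$. We bound the supports of the components $\alpha_{\beta}$, for $\beta\in B$, in decreasing order of $\beta$. Suppose we have computed a finite set $U'$ containing $\supp(\alpha_{\gamma})$ for all $\gamma>\beta$. Comparing components of degree $\beta + f(g)$ in $\alpha d$ shows that $\alpha_{\beta}d^+$ is supported in $T\cup U'\supp(d)$. Find $h\in E$ with $f(h) = \beta$. Then $h^{-1}\alpha_{\beta}$ and $d^+g^{-1}$ lie in $\Q H_{i+1}$, and their product is supported in the computable finite set
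\[
H_{i+1}\cap h^{-1}\left(T\cup U'\supp(d)\right)g^{-1}.
\]
The inductive hypothesis now bounds $\supp(\alpha_{\beta})$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{rational}]
We construct algorithms (1) and (2) for the group $\Gamma_n = G/G_{\Q}^{(n)}$ and its series $G_{\Q}^{(i)}/G_{\Q}^{(n)}$, by induction on $n$ and uniformly in $w$. For $n = 0$ there is nothing to do. Suppose we have them for $\Gamma_n$, so that we can compute in $\Q\Gamma_n$. Let $x_1, \ldots, x_k$ represent elements of $G_{\Q}^{(n)}$. By \eqref{homology}, a linear relation among their classes in $H_1(G_{\Q}^{(n)}, \Q)$ is a tuple $(c_1, \ldots, c_k)\in\Q^k$ such that
\[
c_1[x_1] + \ldots + c_k[x_k] = \alpha\delta\qquad\text{for some }\alpha\in \Q\Gamma_n.
\]
If $\delta = 0$, this is a finite linear system. Otherwise let $d$ be a non-zero coordinate of $\delta$ and let $T$ be the union of the supports of the same coordinate of the $[x_j]$. Lemma \ref{support} bounds $\supp(\alpha)$, so we again have a finite linear system. Solving it gives (2) for the new factor. The case $k = 1$ decides membership in $G_{\Q}^{(n+1)}$, which gives (1).
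\end{proof}

\begin{proof}[Proof of Corollary \ref{torsion_free}]
We may assume $n\geqslant 1$. The hypothesis gives $G^{(n-1)} = G_{\Q}^{(n-1)}$. By \eqref{homology}, a word $x$ lies in $G^{(n)}$ if and only if it lies in $G^{(n-1)}$ and $[x] = \alpha\delta$ for some $\alpha\in \Z\Gamma_{n-1}$. If $\delta = 0$, we test whether $[x] = 0$. Otherwise there is at most one solution $\alpha\in\Q\Gamma_{n-1}$. We compute it as above and check whether it is integral.
\end{proof}

\section{Tilings and commuting involutions}

Let $e_1, e_2$ be the standard basis of $\Z^2$ and let $C = \{0, \pm e_1, \pm e_2\}$. A \emph{local rule} over a finite alphabet $\Sigma$ is a set $\cR$ of maps $C\to \Sigma$. A \emph{tiling} for $\cR$ is a map $\eta\colon \Z^2\to\Sigma$ such that, for every $p\in\Z^2$, the map $y\mapsto\eta(p+y)$ on $C$ belongs to $\cR$. It is \emph{periodic} if it is invariant under a finite index subgroup of $\Z^2$. A \emph{patch} is a map to $\Sigma$ from a finite subset of $\Z^2$ containing $0$.

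The following is well known; see Robinson \cite{Ro71}.

\begin{lemma}
\label{completion}
There is a local rule for which it is undecidable whether a given patch extends to a tiling.
\end{lemma}

\begin{proof}
Fix a one-tape Turing machine with undecidable halting problem. Write its configurations as bi-infinite words over a finite alphabet $\Sigma_0$, in which the scanned letter also carries the state. Each letter of the next configuration is then a function of three adjacent letters of the current one. Let $\Sigma = \Sigma_0\sqcup\{L, R, *\}$ and impose the following conditions at each $p$:
\begin{itemize}
\item $\eta(p)$ does not carry the halting state;
\item if $\eta(p) = L$ then $\eta(p-e_1) = L$, and if $\eta(p) = R$ then $\eta(p+e_1) = R$;
\item if none of $\eta(p-e_1), \eta(p), \eta(p+e_1)$ is $*$, then $\eta(p+e_2)$ is the letter computed from them, with $L$ and $R$ read as blanks.
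\end{itemize}
Write an initial configuration on the horizontal axis between one $L$ and one $R$. Any tiling extending this patch displays the whole computation in the upper half-plane, so the machine does not halt. Conversely, if it does not halt, we obtain a tiling by filling the lower half-plane with $*$.
\end{proof}

A set of Wang tiles is a special case of a local rule. The result of Gurevich and Koryakov \cite{GK72} therefore takes the following form.

\begin{theorem}[Gurevich--Koryakov]
\label{GK}
No decidable set of local rules contains every rule that has no tiling and omits every rule that has a periodic tiling.
\end{theorem}

We now rewrite tilings in binary. Identify $\Sigma$ with $\{1, \ldots, N\}$, put $K = 4N+5$ and, for $s\in\Sigma$, define a \emph{code word} of length $K$ by
\[
c(s) = 11110\,(10)^{2s}\,0^{4(N-s)}.
\]
Each code word has an even number of ones, ends with $0$ and contains $1111$ at its start and nowhere else. Hence no non-empty proper suffix of a code word is a prefix of a code word. In other words, \emph{distinct occurrences of code words cannot overlap}.

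Let $\Xi = \{0, 1\}^{\Z^2}$. A point $p$ is \emph{marked} by $\xi\in\Xi$, with label $s$, if the values of $\xi$ at $p, p+e_2, \ldots, p+(K-1)e_2$ spell $c(s)$. A marked point $p$ is \emph{sound} if the five points $p$, $p\pm e_1$, $p\pm Ke_2$ are all marked and their labels form an element of $\cR$. Otherwise it is \emph{faulty}. We use the same terms for partial maps defined at the relevant points.

For $\eta\colon\Z^2\to\Sigma$, define $\xi_{\eta}\in\Xi$ by writing $c(\eta(i, j))$ upwards from $(i, Kj)$. Its marked points are exactly those of $\Z\times K\Z$, and they are all sound when $\eta$ is a tiling.

\begin{lemma}
\label{fault}
Suppose that $\xi\in\Xi$ marks $0$ and is not of the form $\xi_{\eta}$ for a tiling $\eta$. Then there are marked points $0 = p_0, \ldots, p_l$ such that $p_l$ is faulty and $p_{i+1} - p_i\in\{\pm e_1, \pm Ke_2\}$ for all $i<l$.
\end{lemma}

\begin{proof}
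Otherwise, by induction on the distance from $0$, every point of $\Z\times K\Z$ is marked and sound. Their labels form a tiling $\eta$ with $\xi = \xi_{\eta}$.
\end{proof}

A \emph{pattern} is a map $\pi\colon A\to\{0, 1\}$ with $A\subset\Z^2$ finite. Given commuting elements $u_p$ of a ring, for $p\in\Z^2$, put
\[
\eps_{\pi} = \prod_{p\in A}\left(1 + (-1)^{\pi(p)}u_p\right).
\]
The sum of the $\eps_{\pi}$ over all patterns with domain $A$ is $2^{|A|}$. If $u_p^2 = 1$ for all $p$, then $\eps_{\pi}^2 = 2^{|A|}\eps_{\pi}$, and $\eps_{\pi}\eps_{\rho} = 0$ whenever $\pi$ and $\rho$ disagree at some point.

Let $M$ be an abelian group on which the $u_p$ act as commuting automorphisms with $u_p^2 = 1$. For $\xi\in\Xi$, define
\[
M_{\xi} = M[\tfrac12]\Big/\sum_{p\in\Z^2}\left(u_p - (-1)^{\xi(p)}\right)M[\tfrac12].
\]
Then $\eps_{\pi}$ acts on $M_{\xi}$ as $2^{|A|}$ if $\xi$ extends $\pi$, and as zero otherwise.

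\begin{lemma}
\label{local_global}
If $m\in M$ has trivial image in $M_{\xi}$ for every $\xi\in\Xi$, then $2^jm = 0$ for some $j\geqslant 0$.
\end{lemma}

\begin{proof}
We work in $M[\frac12]$. For each $\xi$, the element $m$ lies in the sum of finitely many of the subgroups defining $M_{\xi}$. Hence $\eps_{\pi}m = 0$ for some finite restriction $\pi$ of $\xi$. By compactness of $\Xi$, there is a finite list of such patterns $\pi$ so that each element of $\Xi$ extends one of them. Let $A$ be the union of their domains. Every pattern $\rho$ on $A$ extends a pattern on the list, so $\eps_{\rho}m = 0$. Summing over $\rho$ gives $2^{|A|}m = 0$ in $M[\frac12]$.
\end{proof}

\section{The third derived subgroup of a one-relator group}

From now on $F$ is free on $a, b$, and $[g, h] = ghg^{-1}h^{-1}$. For $p = (i, j)\in\Z^2$, put
\[
u = [a, b], \qquad t_p = a^ib^j, \qquad u_p = t_put_p^{-1}, \qquad h_p = t_p\,a\,t_{p+e_1}^{-1}.
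\]
We have $h_{(i, 0)} = 1$, and the remaining $h_p$ form the Schreier basis of $F'$ for the transversal $\{t_p\}$. Moreover,
\begin{equation}
\label{basis}
u_p = h_ph_{p+e_2}^{-1},
\end{equation}
so the $u_p$ also form a free basis of $F'$. Note that $t_qu_pt_q^{-1}\equiv u_{p+q}$ modulo $F''$.

We write $F''/F'''$ additively, as a left $\Z F$-module under conjugation. The $u_p$ act on it as commuting operators, so each $\eps_{\pi}$ acts on it. Let $\zeta\in F''/F'''$ be the class of $[u, bub^{-1}]$. Then $\zeta_p := t_p\zeta$ is the class of $[u_p, u_{p+e_2}]$.

Fix a local rule $\cR$ over $\Sigma$, and put
\[
D = \{-1, 0, 1\}\times\{-K-3, \ldots, 2K\}, \qquad \kappa = 2^{|D|}.
\]
A pattern $\rho$ on $D$ determines which of the points $0, -e_2, -2e_2, -3e_2$ are marked, and whether they are sound. At most one of them is marked, since code words cannot overlap. Define
\[
r_{\rho} =
\begin{cases}
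3\zeta & \text{if $0$ is marked,}\\
b^{-1}(1-a)\zeta & \text{if $-e_2$ is marked,}\\
b^{-2}(1-b^K)\zeta & \text{if $-2e_2$ is marked,}\\
\kappa^2b^{-3}\zeta & \text{if $-3e_2$ is marked and faulty,}\\
0 & \text{otherwise.}
\end{cases}
\]
Our relator is
\[
w_{\cR} = u^2v, \qquad\text{where $v\in F''$ represents}\quad \sum_{\rho\colon D\to\{0, 1\}}\eps_{\rho}r_{\rho}\in F''/F'''.
\]
For each pattern $\pi$ that marks $0$, let $z_{\pi}\in F''$ be a word representing $\kappa^2\eps_{\pi}\zeta$. Such words can be written down effectively as products of conjugates of $[u, bub^{-1}]^{\pm1}$. We also write $v$ and $z_{\pi}$ for their classes.

\begin{lemma}
\label{translates}
Let $\xi\in\Xi$ and let $\lambda$ be a homomorphism from $F''/F'''$ to an abelian group such that $\lambda(u_pm) = (-1)^{\xi(p)}\lambda(m)$ for all $p$ and $m$. Then $\lambda(t_qv) = \kappa\lambda(m_q)$ for all $q\in\Z^2$, where
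\[
m_q =
\begin{cases}
3\zeta_p & \text{if $q = p$ with $p$ marked by $\xi$,}\\
\zeta_p - h_p\zeta_{p+e_1} & \text{if $q = p+e_2$ with $p$ marked by $\xi$,}\\
\zeta_p - \zeta_{p+Ke_2} & \text{if $q = p+2e_2$ with $p$ marked by $\xi$,}\\
\kappa^2\zeta_p & \text{if $q = p+3e_2$ with $p$ marked by $\xi$ and faulty,}\\
0 & \text{otherwise.}
\end{cases}
\]
\end{lemma}

\begin{proof}
The operator $t_q\eps_{\rho}t_q^{-1}$ is the one associated with the translate of $\rho$ by $q$. So $\lambda(t_q\eps_{\rho}r_{\rho})$ vanishes unless $\rho(y) = \xi(q+y)$ for all $y\in D$, in which case it equals $\kappa\lambda(t_qr_{\rho})$. For this $\rho$ we have $t_qr_{\rho} = m_q$, because $t_{p+ke_2}b^{-k} = t_p$, $t_pa = h_pt_{p+e_1}$ and $t_pb^K = t_{p+Ke_2}$.
\end{proof}

\begin{proposition}
\label{key}
Let $\pi$ be a pattern that marks $0$. Then $z_{\pi}$ is non-trivial in $S_3(w_{\cR})$ if and only if $\xi_{\eta}$ extends $\pi$ for some tiling $\eta$. If $\eta$ can be chosen periodic, then $z_{\pi}$ is non-trivial in a finite quotient of $S_3(w_{\cR})$.
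\end{proposition}

\begin{proof}
Suppose first that there is no such tiling. Let $G = F/\normal{w_{\cR}}$ and $M = G''/G'''$. Since $u^2 = v^{-1}$ in $G$, each $u_q^2$ lies in $G''$. So the $u_q$ act on $M$ as commuting automorphisms of order at most two. Let $s_q\in M$ be the class of $u_q^2$. Then
\begin{equation}
\label{relation}
s_q + t_qv = 0 \qquad\text{and}\qquad u_qs_q = s_q
\end{equation}
in $M$ for all $q\in\Z^2$.

We claim that $3z_{\pi} = 0$ in $M$. If a pattern $\rho$ on $D$ marks $0$, then $\eps_{\rho}$ has $1-u_0$ as a factor, and so $\eps_{\rho}s_0 = 0$. By \eqref{relation},
\[
0 = \eps_{\rho}v = \kappa\eps_{\rho}r_{\rho} = 3\kappa\eps_{\rho}\zeta.
\]
If $\rho$ does not mark $0$, then it disagrees with $\pi$ and $\eps_{\pi}\eps_{\rho} = 0$. As $\sum_{\rho}\eps_{\rho} = \kappa$, we obtain $3z_{\pi} = \sum_{\rho}3\kappa\eps_{\pi}\eps_{\rho}\zeta = 0$.

Next we claim that $z_{\pi}$ vanishes in $M_{\xi}$ for every $\xi\in\Xi$. This is clear if $\xi$ does not extend $\pi$, so suppose that it does. Let $\lambda\colon F''/F'''\to M_{\xi}$ be the natural map. If $\xi(q) = 1$, then $u_q$ acts on $M_{\xi}$ as $-1$, so \eqref{relation} shows that $s_q$ and $t_qv$ both vanish in $M_{\xi}$. Since code words begin with $1111$, this applies to $q = p+ke_2$ whenever $p$ is marked and $0\leqslant k\leqslant 3$. Now $\kappa$ is invertible on $M_{\xi}$ and each $h_p$ acts on it as $\pm1$. Hence Lemma \ref{translates} gives
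\[
\lambda(\zeta_p) = \pm\lambda(\zeta_{p+e_1}), \qquad \lambda(\zeta_p) = \lambda(\zeta_{p+Ke_2})
\]
for every marked point $p$, and $\lambda(\zeta_p) = 0$ for every faulty one. Following the path from Lemma \ref{fault}, we find that $\lambda(\zeta) = 0$, and so $\lambda(z_{\pi}) = 0$.

By Lemma \ref{local_global}, $z_{\pi}$ is killed in $M$ by a power of $2$. It is also killed by $3$, so it is zero. Thus $z_{\pi}$ is trivial in $S_3(w_{\cR})$.

Now suppose that $\xi = \xi_{\eta}$ extends $\pi$, where $\eta$ is a tiling. Let $\Delta$ be the group of maps $x\mapsto\pm x+c$ of $\F_3$. It has order six, and its derived subgroup is the group of translations, which we identify with $\F_3$. Define a homomorphism $\theta\colon F'\to\Delta$ on the basis $\{u_p\}$ by
\[
\theta(u_p) =
\begin{cases}
x\mapsto x & \text{if $\xi(p) = 0$,}\\
x\mapsto 1-x & \text{if $p - e_2\in\Z\times K\Z$,}\\
x\mapsto -x & \text{otherwise.}
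\end{cases}
\]
The first two cases are disjoint, so $\theta(u_p)$ has linear part $(-1)^{\xi(p)}$. As $\Delta$ is metabelian, $\theta$ kills $F'''$ and induces a map $\lambda\colon F''/F'''\to\F_3$ satisfying the hypothesis of Lemma \ref{translates}.

The marked points of $\xi$ are those of $\Z\times K\Z$, and none is faulty. For each of them, $\lambda(\zeta_p)$ is the commutator of $x\mapsto -x$ and $x\mapsto 1-x$, so $\lambda(\zeta_p) = 1$. If $p = (i, Kj)$, then by \eqref{basis} the element $h_p$ is a product of elements $u_q^{\pm1}$ in which $q$ runs once over the positions of $|j|$ whole code words. Each code word has an even number of ones, so $\theta(h_p)$ has linear part $1$. It follows that $\lambda(m_q) = 0$ in every case of Lemma \ref{translates}. Hence
\[
\theta\left(t_qw_{\cR}t_q^{-1}\right) = \theta(u_q)^2\,\theta\left(t_qvt_q^{-1}\right) = 1\qquad\text{for all $q\in\Z^2$.}
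\]
The elements $t_qw_{\cR}t_q^{-1}$ normally generate $\normal{w_{\cR}}$ in $F'$, so $\theta$ kills $\normal{w_{\cR}}F'''$. On the other hand, $\lambda(z_{\pi})$ is a power of $2$ times $\lambda(\zeta) = 1$, which is non-zero in $\F_3$. Thus $z_{\pi}$ is non-trivial in $S_3(w_{\cR})$.

Finally, suppose that $\eta$ is periodic, so that $p\mapsto\theta(u_p)$ is invariant under $k\Z^2$ for some $k\geqslant 1$. Since $h_{(i, 0)} = 1$ and $|\Delta| = 6$, it follows from \eqref{basis} that $p\mapsto\theta(h_p)$ is invariant under $6k\Z^2$. In the Cayley graph of $\Z^2$, label the edge from $p$ to $p+e_1$ by $\theta(h_p)$ and each vertical edge by $1$. Multiplying labels along paths from $0$ defines a homomorphism to $\Delta$ on the preimage of $6k\Z^2$ in $F$, and this homomorphism extends $\theta$. Its kernel has finite index in $F$, contains the normal subgroup $\normal{w_{\cR}}F'''$ and does not contain $z_{\pi}$. The normal core of this kernel gives the required finite quotient.
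\end{proof}

\begin{proof}[Proof of Theorem \ref{main} for $n = 3$]
Let $\cR$ be the rule from Lemma \ref{completion}. Given a patch $P$, let $\pi$ be the pattern obtained by writing $c(P(i, j))$ upwards from $(i, Kj)$ for each $(i, j)$ in the domain of $P$. Then $\xi_{\eta}$ extends $\pi$ if and only if $\eta$ extends $P$. By Proposition \ref{key}, $z_{\pi}$ is non-trivial in $S_3(w_{\cR})$ if and only if $P$ extends to a tiling, and this is undecidable.
\end{proof}

For this relator, $G/G''$ has decidable word problem and $\Z[G/G'']\delta$ has undecidable membership problem. So, in contrast with Lemma \ref{support}, no algorithm can find from a multiple of $\delta$ a finite set supporting one of its multipliers and also halt on non-multiples.

\subsection{Higher derived lengths}

Let $\phi\colon F\to F$ be the endomorphism with $\phi(a) = u$ and $\phi(b) = bub^{-1}$. Its image lies in $F'$, so $\phi(F^{(n)})\leqslant F^{(n+1)}$ for all $n$.

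\begin{lemma}
\label{lift}
Let $w\in F'$, let $z\in F$ and let $n\geqslant 1$. Then $z$ is trivial in $S_n(w)$ if and only if $\phi(z)$ is trivial in $S_{n+1}(\phi(w))$. If $z$ is non-trivial in a finite quotient of $S_n(w)$, then $\phi(z)$ is non-trivial in a finite quotient of $S_{n+1}(\phi(w))$.
\end{lemma}

\begin{proof}
We have $\phi(\normal{w}F^{(n)})\leqslant\normal{\phi(w)}F^{(n+1)}$, which gives one implication. Now let $E$ be any quotient of $S_n(w)$ in which $z$ is non-trivial, and let $A, B\in E$ be the images of $a, b$. Define $g\colon\Z/5\Z\to E$ by
\[
(g(0), \ldots, g(4)) = \left(A, B, 1, (AB)^{-1}, 1\right).
\]
The product of these values is $1$, so there is a map $f\colon\Z/5\Z\to E$ with $g(j) = f(j)f(j+1)^{-1}$ for all $j$. Map $F$ to the wreath product $E\wr\Z/5\Z$ by sending $a$ to $f$ and $b$ to the element $\beta\in\Z/5\Z$ for which $(\beta f\beta^{-1})(j) = f(j+1)$ on the base group. Then $u$ maps to $g$. So, for any word $x = x(a, b)$, the element $\phi(x)$ maps to the function
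\[
j\mapsto x(g(j), g(j+1)).
\]
For $x = w$ this function is trivial. Indeed, $w(A, B) = 1$, while for $j\neq 0$ one of the two arguments is $1$ and $w\in F'$. For $x = z$ it is non-trivial at $j = 0$. The wreath product has derived length at most $n+1$, so our map factors through $S_{n+1}(\phi(w))$. Taking $E = S_n(w)$, and then $E$ finite, proves the remaining statements.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Let $w_{\cR}\in F'$ be the relator used for $n = 3$ and put $w = \phi^{n-3}(w_{\cR})\in F^{(n-2)}$. By Lemma \ref{lift}, $\phi^{n-3}$ reduces the word problem for $S_3(w_{\cR})$ to that for $S_n(w)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{isomorphism}]
Given a local rule $\cR$, we compare $w_{\cR}$ with the relator $w_{\emptyset}$ of the empty rule over the same alphabet. The words $z_{\pi}$ are the same for both rules. For the empty rule every marked point is faulty, so $w_{\cR}^{-1}w_{\emptyset}$ lies in $F''$ and represents
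\[
\sum_{\rho}\kappa^2\eps_{\rho}b^{-3}\zeta = \sum_{\rho}b^{-3}z_{\rho'}\in F''/F'''.
\]
Here $\rho$ ranges over the patterns on $D$ for which $-3e_2$ is marked and $\cR$-sound, and $\rho'$ is the translate of $\rho$ by $3e_2$, which marks $0$.

The empty rule has no tiling, so by Proposition \ref{key} every $z_{\pi}$ is trivial in $S_3(w_{\emptyset})$. Hence so is $w_{\cR}$. Put $w = \phi^{n-3}(w_{\cR})$ and $w' = \phi^{n-3}(w_{\emptyset})$. By Lemma \ref{lift}, the identity of $F$ induces an epimorphism
\[
\psi\colon S_n(w)\to S_n(w').
\]
If $\cR$ has no tiling, then the same argument applies with the two rules exchanged, and $\psi$ is an isomorphism.

Suppose instead that $\cR$ has a periodic tiling $\eta$, and let $\pi$ be the code word of $\xi_{\eta}$ at $0$. By Proposition \ref{key} and Lemma \ref{lift}, $\phi^{n-3}(z_{\pi})$ lies in $\ker(\psi)$ and is non-trivial in some finite quotient $E$ of $S_n(w)$. So $S_n(w)$ has strictly more homomorphisms to $E$ than $S_n(w')$ does. Both numbers are finite, so the groups are not isomorphic.

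The words $w$ and $w'$ are computable from $\cR$. A solution to the isomorphism problem would therefore contradict Theorem \ref{GK}.
\end{proof}

Our relators are squares modulo a term of the derived series, and all of the computation is carried by the correction term $v$. We do not know what happens when there is no such term.

\begin{question}
Let $r\in F$ be such that every factor of the derived series of $F/\normal{r}$ is torsion-free. Does $S_n(r^k)$ have decidable word problem for all $n\geqslant 3$ and $k\geqslant 2$?
\end{question}

\begin{thebibliography}{BMS02}

\bibitem[BGS85]{BGS85}
G. Baumslag, D. Gildenhuys and R. Strebel, \emph{Algorithmically insoluble problems about finitely presented solvable groups, Lie and associative algebras. II}, J. Algebra \textbf{97} (1985), 278--285.

\bibitem[BMS02]{BMS02}
G. Baumslag, A. G. Myasnikov and V. Shpilrain, \emph{Open problems in combinatorial group theory. Second edition}, Contemp. Math. \textbf{296}, Amer. Math. Soc., 2002, 1--38.

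\bibitem[Gra15]{Gr15}
{\L}. Grabowski, \emph{Vanishing of $\ell^2$-cohomology as a computational problem}, Bull. Lond. Math. Soc. \textbf{47} (2015), 233--247.

\bibitem[GR06]{GR06}
C. K. Gupta and N. S. Romanovskii, \emph{The word problem for polynilpotent groups with a single primitive defining relation}, Algebra and Logic \textbf{45} (2006), 17--25.

\bibitem[GK72]{GK72}
Yu. Sh. Gurevich and I. O. Koryakov, \emph{Remarks on Berger's paper on the domino problem}, Siberian Math. J. \textbf{13} (1972), 319--321.

\bibitem[Hal59]{Ha59}
P. Hall, \emph{On the finiteness of certain soluble groups}, Proc. London Math. Soc. (3) \textbf{9} (1959), 595--622.

\bibitem[Hig40]{Hi40}
G. Higman, \emph{The units of group-rings}, Proc. London Math. Soc. (2) \textbf{46} (1940), 231--248.

\bibitem[Kha81]{Kh81}
O. G. Kharlampovich, \emph{A finitely presented solvable group with unsolvable word problem}, Izv. Akad. Nauk SSSR Ser. Mat. \textbf{45} (1981), 852--873.

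\bibitem[KM]{Kou}
E. I. Khukhro and V. D. Mazurov (eds.), \emph{Unsolved problems in group theory. The Kourovka Notebook}, arXiv:1401.0300.

\bibitem[Lin24]{Li24}
M. Linton, \emph{Residually rationally solvable one-relator groups}, arXiv preprint, 2024.

\bibitem[LN25]{LN25}
M. Linton and C.-F. Nyberg-Brodda, \emph{The theory of one-relator groups: history and recent progress}, arXiv:2501.18306.

\bibitem[LS11]{LS11}
M. Lohrey and B. Steinberg, \emph{Tilings and submonoids of metabelian groups}, Theory Comput. Syst. \textbf{48} (2011), 411--427.

\bibitem[Mag32]{Ma32}
W. Magnus, \emph{Das Identit\"atsproblem f\"ur Gruppen mit einer definierenden Relation}, Math. Ann. \textbf{106} (1932), 295--307.

\bibitem[NN59]{NN59}
B. H. Neumann and H. Neumann, \emph{Embedding theorems for groups}, J. London Math. Soc. \textbf{34} (1959), 465--479.

\bibitem[Rem73]{Re73}
V. N. Remeslennikov, \emph{An example of a group, finitely presented in the variety $\mathfrak{A}^5$, with unsolvable word problem}, Algebra i Logika \textbf{12} (1973), 577--602.

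\bibitem[Rob71]{Ro71}
R. M. Robinson, \emph{Undecidability and nonperiodicity for tilings of the plane}, Invent. Math. \textbf{12} (1971), 177--209.

\end{thebibliography}

\end{document}
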